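\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Int}{\operatorname{int}}

\title{The $C^0$-closure of the space of contact structures on a $3$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine which continuous plane fields on a closed oriented $3$-manifold are $C^0$-limits of positive contact structures. They are exactly those that carry a parallel transport with non-positive holonomy, other than a foliation by spheres on $S^2\times S^1$. For Lipschitz plane fields the criterion reduces to $\alpha\wedge d\alpha\ge0$, while for H\"older plane fields there is no local criterion. We also show that the contact approximation of a taut $C^0$-foliation on an atoroidal manifold need not be unique.
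\end{abstract}
\maketitle

\section{Introduction}
A positive confoliation is a plane field $\ker\alpha$ with $\alpha\wedge d\alpha\ge0$. Eliashberg and Thurston \cite{ET} proved that a $C^2$-confoliation on a closed $3$-manifold is a $C^0$-limit of contact structures unless it is the foliation by spheres on $S^2\times S^1$. For foliations the regularity assumption was removed by Bowden and by Kazez and Roberts, who also treated foliations by planes.

\begin{thm}[\cite{Bo,KR}]\label{old}
On a closed oriented $3$-manifold, the tangent plane field of any $C^0$-foliation other than a foliation by spheres is a $C^0$-limit of positive and of negative contact structures.
\end{thm}

These results give sufficient conditions for lying in the closure of the space of contact structures. At the end of \cite{Bo}, Bowden asks for a notion of $C^0$-confoliation that characterises such limits. The purpose of this article is to supply one.

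A continuous plane field does not determine a parallel transport, because its integral curves need not be unique. A $C^0$-foliation amounts to a choice of transport with trivial local holonomy. In a limit of contact structures integral curves can also merge, like the leaves of a branching foliation \cite{BI}, and one must remember their order. We therefore define a positive $C^0$-confoliation to be a coherent, order-preserving choice of lifts of paths whose holonomy around small loops is non-positive (Definition \ref{defconf}).

\begin{thm}\label{main}
A continuous plane field on a closed oriented $3$-manifold is a $C^0$-limit of positive contact structures if and only if it is tangent to a positive $C^0$-confoliation that is not a foliation by spheres on $S^2\times S^1$.
\end{thm}

This contains Theorem \ref{old} and the theorem of Eliashberg and Thurston, and the proof assumes neither. The transport is additional data, and one may hope to replace it by a local condition on the plane field. In the H\"older scale this is possible precisely at the Lipschitz endpoint.

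\begin{thm}\label{lip}
\begin{enumerate}
\item[(a)] A Lipschitz plane field $\ker\alpha$ that is not a foliation by spheres is a $C^0$-limit of positive contact structures if and only if $\alpha\wedge d\alpha\ge0$ almost everywhere.
\item[(b)] For each $\nu<1$ there is a $C^\nu$ plane field on $T^3$ that is not a $C^0$-limit of contact structures, although every point has a neighbourhood on which it is a limit of contact structures of either sign.
\end{enumerate}
\end{thm}

Our methods also bear on uniqueness. Vogel \cite{Vo} showed that all positive contact structures near a $C^2$-foliation are isotopic, provided it has no sphere or torus leaf and is not a foliation by planes or by cylinders. Bowden and Massoni \cite{BM} extended this to $C^1$-foliations without invariant transverse measure. Kazez and Roberts \cite[\S1, Question 1]{KR} asked whether uniqueness holds for taut $C^0$-foliations on irreducible atoroidal manifolds. As Bowden suspected for general $C^0$-foliations, it fails.

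\begin{thm}\label{nonunique}
There is a taut $C^0$-foliation on a closed irreducible atoroidal $3$-manifold whose tangent plane field lies in the $C^0$-closure of two distinct isotopy classes of positive contact structures.
\end{thm}

\noindent Atoroidal means here that there is no embedded incompressible torus. The example is Seifert fibered.

We now compare the proofs of Theorems \ref{old} and \ref{main}.

\subsection*{Foliations}
In \cite{Bo,KR} one blows up leaves to create attracting holonomy near each minimal set. One then makes the plane field contact there and spreads contactness along the leaves. All the steps have to be $C^0$-small, and they use the foliation charts.

\subsection*{The general case}
There are no such charts, and we separate the metric part of the problem from the rest.
\begin{enumerate}
\item We choose finitely many small discs such that \emph{every} smooth plane field that is transverse to a fixed flow and parallel to the discs can be isotoped close to the given one.
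\item We encode the confoliation by finitely many homeomorphisms of intervals subject to inequalities.
\item We alter these homeomorphisms until no leaves remain. The alterations need not be small.
\item We realise the result by a smooth confoliation in which every point is accessible from the contact region.
\end{enumerate}

Several ingredients have precedents. Building a contact structure from holonomy inequalities on a $2$-skeleton is due to Colin \cite{Co}. The objects in (2) are a version of the contaminations carried by branched surfaces of Oertel and \'Swi\k{a}tkowski \cite{OS}; see also \cite{BP}. Step (3) follows the strategy of \cite{ET,Bo,KR}, with blow-ups as in \cite{Di}, and adapts ideas of Sacksteder \cite{Sa}, Tischler \cite{Ti} and Connes \cite{Cn}. For a converse to Theorem \ref{old} involving contact structures of both signs see \cite{Ma}, and for a version with boundary see \cite{MZ}.

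\subsection*{Outline of the paper}
Section \ref{sconf} defines $C^0$-confoliations and proves necessity. Sections \ref{sdiscs} to \ref{ssmooth} carry out the four steps, which are assembled in Section \ref{sproof}. Theorems \ref{lip} and \ref{nonunique} are proved in Section \ref{scons}.

\medskip
\noindent{\bf Conventions:} $M$ is a closed connected oriented $3$-manifold and plane fields are cooriented. A $C^0$-foliation has $C^1$ leaves tangent to a continuous plane field. Contact structures are smooth.

\section{$C^0$-confoliations and holonomy}\label{sconf}
Let $\xi$ be a continuous plane field and $V$ a smooth positively transverse vector field with flow $\varphi_t$. We call its orbits vertical. A {\bf flow box} is an oriented chart $Q\times I$ with $Q\subset\R^2$ and $V=\partial_z$. Paths in $Q$ are piecewise smooth and immersed. A path in $M$ is {\bf Legendrian} if it is piecewise $C^1$, is tangent to $\xi$, and projects to such a path in flow boxes.

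\begin{defn}\label{defconf}
A {\bf positive $C^0$-confoliation} tangent to $\xi$ consists of a vector field $V$ as above, a surjection $\pi\colon\widehat M\to M$ from a set, a linear order on each $\pi^{-1}(p)$, and a class of maps from compact intervals to $\widehat M$, called {\bf horizontal paths}. These project to Legendrian paths, and the class is closed under restriction, concatenation, reversal and reparametrisation. The preimage of a vertical segment is ordered first by height and then by the given orders.

Each point of $M$ must have a neighbourhood $U$ in a flow box $Q\times I$ such that the following holds for some $l>0$, all paths $c$ in $Q$ of length at most $l$, and all $x,y\in\pi^{-1}(U)$ over $c(0)$.
\begin{enumerate}
\item[(C1)] Exactly one horizontal path over $c$ starts at $x$. Its endpoint is denoted $h_c(x)$.
\item[(C2)] If $x<y$ then $h_c(x)<h_c(y)$.
\item[(C3)] If $c$ is a counterclockwise simple closed curve then $h_c(x)\le x$.
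\end{enumerate}
\end{defn}

By compactness these conditions hold for all uniformly short paths. A $C^0$-foliation is an example, with $\widehat M=M$ and the leafwise paths as horizontal paths. Smooth confoliations and the $C^0$-confoliations of \cite{Bo} are also examples with $\widehat M=M$.

A {\bf plaque} is a section of $\widehat M$ over an open disc in $Q$ that sends all paths to horizontal paths. Call two points equivalent if a horizontal path joins them. A {\bf leaf} is an equivalence class each point of which lies on a plaque; the plaques make it an oriented surface. The confoliation is a {\bf foliation by spheres} if every point of $\widehat M$ lies on a spherical leaf.

\begin{lem}\label{cut}
Consider a finite cellulation of a disc by embedded discs, with an ordered set at each vertex and an increasing bijection along each edge. Suppose the holonomy around each cell is at most $\id$. Then so is the holonomy around every counterclockwise simple closed edge path $c$. If the latter fixes $x$, then $x$ extends to a parallel section over all edges enclosed by $c$.
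\end{lem}
\begin{proof}
If $c$ does not bound a cell, an edge path cuts it into two smaller simple closed curves. Up to conjugacy its holonomy is the product of theirs. A product of two maps that are at most $\id$ is at most $\id$, and it fixes a point only if both factors do. Now use induction.
\end{proof}
\noindent Only simple paths occur here. So the lemma also applies to partially defined maps, as long as lifts of simple paths stay in their domains.

\begin{lem}\label{plaque}
Let $\Sigma$ be a closed connected cellulated surface mapped to $M$ so as to be locally a continuous graph in flow boxes. Suppose the cells have sufficiently short boundaries and the $1$-skeleton lifts to $\widehat M$ by horizontal paths. Then $\Sigma$ covers a leaf.
\end{lem}
\begin{proof}
By Lemma \ref{cut}, the lift extends consistently over any short arcs that subdivide a cell. For an interior point $q$ of a cell, define $s(q)$ by lifting a generic straight chord through $q$. Two such chords give the same value. Given a short smooth embedded arc in the cell, add it together with generic chords through its ends. This shows that $s$ lifts the arc horizontally, so $s$ is a plaque. For a point of the $1$-skeleton, first add a small circle around it and then argue in the disc it bounds. The plaques agree on overlaps, and by compactness and (C1) their union is a leaf.
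\end{proof}

We use two facts about a \emph{smooth} positive confoliation $\eta$.
\begin{enumerate}
\item[(E1)] (\cite[\S1.3]{ET}) Suppose $\eta$ is a complete connection on the product of a disc with $\R$. Then its holonomy around a counterclockwise simple closed curve is at most $\id$, and it moves every lift that passes through the contact region.
\item[(E2)] (\cite[\S2.8]{ET}, see also \cite{Al}) Suppose $\eta$ is defined on $M$ and is {\bf transitive}: each point is joined by a Legendrian path to a point where $\eta$ is contact. Then $\eta$ is a $C^0$-limit of positive contact structures.
\end{enumerate}
In a flow box, a vertical change of coordinates makes the lifts of the radii from a given point level. In such {\bf radial coordinates} $(\rho,\theta,z)$ the plane field is the kernel of $\alpha=dz+a\,d\theta$, where $a$ vanishes on the axis, and
\[\alpha\wedge d\alpha=\partial_\rho a\; d\rho\wedge d\theta\wedge dz.\]
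Multiplying $a$ by a cut-off function of $z$ preserves $\partial_\rho a\ge0$ and makes the connection complete. So (E1) gives (C3) for $\eta$, with $U$ and $l$ depending only on a bound for the slope of $\eta$.

\begin{prop}\label{nec}
A $C^0$-limit $\xi$ of positive contact structures $\xi_n$ is tangent to a positive $C^0$-confoliation without leaves.
\end{prop}
\begin{proof}
Fix $V$ and a non-principal ultrafilter on $\mathbb N$. Let $\widehat M$ consist of the pairs $(p,[s_n])$, where $s_n\to0$ along the ultrafilter and sequences are identified if they agree on one of its sets. Think of such a pair as the sequence $\varphi_{s_n}(p)$. Set $\pi(p,[s_n])=p$ and order $\pi^{-1}(p)$ by comparing the $s_n$.

Take a sequence of $\xi_n$-Legendrian lifts of one path, lying in a compact part of a flow box. The lifts are equicontinuous and $\xi_n\to\xi$. So they converge uniformly along the ultrafilter to a $\xi$-Legendrian path, and they define a path in $\widehat M$ over it. Declare finite concatenations of these paths horizontal. Conditions (C1)--(C3) hold for the $\xi_n$ with $U$ and $l$ independent of $n$, so they pass to $\widehat M$. The inequality (C3) is strict for small circles, so there are no plaques.
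\end{proof}

\section{Systems of discs}\label{sdiscs}
A plane field positively transverse to $V$ has a unique defining form with $\alpha(V)=1$. We measure distances between plane fields by the supremum norm of the difference of these forms, using a fixed metric $g_0$ on $TM/\R V$.

Let $\xi=\ker\alpha$ be continuous and fix $\epsilon>0$. For $r>0$ consider the continuous metric
\[g=r^{-2}(g_0+\epsilon^{-2}\alpha^2),\]
and rescale $V$ by a constant so that it has unit length. The slope of a plane relative to $\xi$ in this metric is its distance from $\xi$ divided by $\epsilon$. Affine changes of a finite atlas give a flow box centred at each point $p$ in which $g(p)$ is Euclidean. Given $\delta>0$, the following holds for all small $r$. Each of these charts contains the ball of radius $100$. On that ball $g$ is $\delta$-close to the Euclidean metric and $\xi$ has slope at most $\delta$. The coordinate changes are $\delta$-close in $C^1$ to isometries preserving $\partial_z$.

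A constant is {\bf absolute} if it is independent of $M,\xi,\epsilon,\delta,r$, and $O(\delta)$ refers to absolute constants. We take $\delta$ to be a sufficiently small absolute constant.

Choose a maximal $\frac14$-separated set $\{p_i\}$. A ball of radius $50$ contains at most $n_0$ of its points, with $n_0$ absolute. Set $\ell=1/(20n_0)$. In the chart at $p_i$ let $D_i=\{|q|\le1,\ z=t_i\}$, where $q=(x,y)$. We choose $t_i\in[0,1]$ inductively, at distance at least $5\ell$ from the heights of the earlier discs with $p_j$ within $20$ of $p_i$. Then:
\begin{enumerate}
\item[(D1)] In nearby charts the discs are graphs of slope $O(\delta)$. Two discs that meet one ball of radius $5$ differ in height by at least $4\ell$.
\item[(D2)] Every vertical segment of length $4$ meets the concentric half of some $D_i$.
\end{enumerate}
After a small perturbation we may also assume that the projections of nearby circles $\partial D_i$ are transverse and have no triple points. Write $D=\bigcup D_i$.

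\begin{lem}[Compression]\label{compress}
There is an absolute constant $C_0$ with the following property. Suppose finitely many smooth plane fields $\eta_j$ are positively transverse to $V$ and tangent to $\varphi_t(D)$ for all small $|t|$. Then there is a diffeomorphism $\Phi$, isotopic to the identity and moving points vertically by at most $4$, such that each $\Phi_*\eta_j$ is within $C_0\epsilon$ of $\xi$. The plane fields $\Phi_*\eta_j$ can be made arbitrarily close to each other.
\end{lem}
\begin{proof}
Choose smooth $\chi_i\colon D_i\to[0,1]$ that equal $1$ on the concentric half, vanish near $\partial D_i$, and satisfy $|d\chi_i|\le4$. For small $\kappa>0$ let $H$ be a smooth monotone function that rises from $0$ to $1$ on $[-\kappa,\kappa]$. In a chart, where $D_i$ is the graph of $z_i$, put
\[N(q,z)=\kappa z+\sum_i\chi_i(q)H(z-z_i(q)).\]
The sum runs over the discs near the vertical segment considered. Up to adding a function of $q$, the function $N$ is independent of the chart.

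Let a bar denote convolution in $z$ with a fixed smooth probability density that is supported in $[-4,4]$ and is at least $\frac1{10}$ on $[-3,3]$. By (D2), $\partial_z\bar N\ge\frac1{10}$. Define $\Phi(q,z)=(q,z')$ by
\[\bar N(q,z')=N(q,z).\]
This is independent of the chart, and $|z'-z|\le4$ and $\partial z'/\partial z>0$. Scaling the displacement to zero shows that $\Phi$ is a diffeomorphism isotopic to the identity.

Differentiate along a vector tangent to $\eta_j$. If $\kappa$ is small, then $dz=dz_i$ on this vector wherever $\chi_iH'(z-z_i)\ne0$. Hence
\[(\partial_z\bar N)\,dz'=\kappa\,dz+\sum_i\chi_i\bar H'(z'-z_i)\,dz_i+\sum_i\bigl(H(z-z_i)-\bar H(z'-z_i)\bigr)d\chi_i.\]
Divide by $\partial_z\bar N$. The second term has size $O(\delta)$, since $\sum\chi_i\bar H'\le\partial_z\bar N$. The third is bounded by an absolute constant, since it has at most $n_0$ summands. The first tends to zero with $\kappa$, and it is the only term that depends on $j$.
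\end{proof}

\section{Discrete confoliations}\label{sdiscrete}
\subsection*{Prisms}
A {\bf column} is a vertical segment that has both ends in $\Int D$ and no other point there. Cut $M$ along $D$ and along the columns that meet $\partial D$. Each piece runs from some $D_i$ up to some $D_j$, over a component of $D_i\cap D_j$ minus the intervening discs. Cut it further along at most $n_0$ generic straight lines, so that each intervening disc meets a line. This divides $M$ into {\bf prisms}, each the product of an embedded polygon and a vertical interval.

The bottoms and tops of the prisms give two cellulations of each $D_i$, its upper and lower {\bf patterns}. We may assume they are in general position. Their total length is bounded by an absolute constant.

Let $T$ be the union of the columns through the vertices of the patterns, adding vertices so that each polygon has at least three. The discs cut $T$ into {\bf posts}. The discs and $T$ cut the vertical faces of the prisms into rectangles called {\bf walls}. A wall separates two prisms, its top and bottom lie in $D$, and each of its two sides is a union of posts. Walls and prisms alternate cyclically around a post. Along an arc of $\partial D_i$ there is one prism outside $D_i$, the {\bf outer prism}, whose face consists of the wall above the arc and the wall below it.

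\begin{defn}
A {\bf discrete confoliation} assigns to each horizontally oriented wall $e$ an increasing homeomorphism $h_e$ from its initial side to its terminal side, with inverse maps for opposite orientations. The counterclockwise composition around each prism must be at most $\id$.
\end{defn}

Join each $z$ to $h_e(z)$ by an edge. This gives a graph with vertex set $T$, whose components we call {\bf orbits}. An edge path that goes once around a prism is a {\bf loop}. A loop that does not close up is {\bf strict}. An orbit without strict loops is a {\bf leaf}. Filling in its loops makes a leaf an oriented cellulated surface. If it meets $D_i$, we replace the two patterns on $D_i$ by the single face $D_i$.

Two closed leaves that miss $D$ are {\bf parallel} if they contain the endpoints of an interval none of whose images under compositions of the $h_e$ meets $D$. This is an equivalence relation. A {\bf minimal set} is a non-empty compact union of leaves in which each leaf is dense. It is {\bf exceptional} if it is not a closed leaf, and it then has no isolated points.

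\begin{lem}\label{finite}
Among the minimal sets that miss $D$, there are finitely many exceptional ones and finitely many parallel classes of closed leaves.
\end{lem}
\begin{proof}
Let $K_1,\dots,K_n$ be distinct such sets, no two of them parallel closed leaves. Call the components of $T\setminus\bigcup K_i$ gaps. The highest point of $K_i$ in some post is the lower end of a gap that either meets $D$ or has its upper end in some other $K_j$. Only finitely many gaps join different sets. If no image of this gap met $D$, it would therefore have finite orbit, and $K_i$ and $K_j$ would be parallel closed leaves. So each $K_i$ contains the lower end of a gap that meets $D$, and $n\le|T\cap D|$.
\end{proof}

Points near a closed leaf, on a given side, can be transported along its edge paths. For this we replace each face $D_i$ by its pattern on that side.

\begin{lem}\label{reeb}
Suppose that, on one side of a closed leaf $L$, every non-separating simple cycle has trivial holonomy germ. Then all nearby points on that side lie on closed leaves homeomorphic to $L$. These are parallel to $L$ if $L$ misses $D$.
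\end{lem}
\begin{proof}
Choose a maximal tree in $L$ and a disjoint maximal dual tree. Each remaining edge closes up in the tree to a non-separating simple cycle. Cutting along the tree and these edges gives a disc whose boundary has trivial holonomy germ. Lemma \ref{cut} applies.
\end{proof}

\begin{lem}\label{spheres}
If one leaf of a discrete confoliation is a sphere, then every orbit is a spherical leaf and $M=S^2\times S^1$.
\end{lem}
\begin{proof}
The union of the spherical leaves is open in $T$ by Lemma \ref{reeb}. Let $x_n\to x$ monotonically, with the $x_n$ on distinct spherical leaves. Only finitely many leaves meet $D$, so by Lemma \ref{finite} we may assume that no image of any interval between $x_1$ and $x_n$ meets $D$. The transports of $x_n$ along each edge path then converge to a transport of $x$. Hence the orbit of $x$ is a leaf covered by a sphere, and the union is also closed. As $M$ is connected, the union is all of $T$. Foliating the walls by arcs and the prisms by discs gives a cooriented foliation of $M$ by spheres.
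\end{proof}

\begin{prop}\label{discretise}
Suppose $\xi$ is tangent to a positive $C^0$-confoliation that is not a foliation by spheres on $S^2\times S^1$. Then for small $r$ there is a discrete confoliation without spherical leaves.
\end{prop}
\begin{proof}
Let $C_i$ be the common refinement of the two patterns on $D_i$. For small $r$, conditions (C1)--(C3) apply to all simple paths in $C_i$, and their lifts change height by $O(\delta)$. Let $T^+$ be the union of $T$ and the vertical segments of length $2\ell$ centred at the vertices of the $C_i$. Choose a countable set $Y\subset\pi^{-1}(T^+)$ with dense image that is closed under transport along the walls and the edges of the $C_i$. Replace $Y$ by $Y\times\mathbb Q$, ordered lexicographically, with transport acting trivially on $\mathbb Q$. Over each vertical segment we now have a countable dense order.

\emph{Making the transport flat on $D_i$.} Measure heights from $D_i$. Choose a maximal tree in $C_i$ and a section $s$ over the vertices, at heights $O(\delta)$, that is parallel along the tree. The remaining edges are dual to a tree whose vertices are the cells and the exterior of $D_i$. We treat the cells in order of decreasing distance from the exterior in this tree.

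Let $e$ be the edge that leads from a cell $A$ towards the exterior. Orient it as part of $\partial A$, from $v$ to $w$. Let $u$ be the transport from $v$ to $w$ along the rest of $\partial A$. Inductively $h_e\le u$ and $u(s(v))=s(w)$. If $h_e(s(v))\ne s(w)$, choose an automorphism $k\ge\id$ of the order over $w$, supported at heights $O(\delta)$, with $kh_e(s(v))=s(w)$. Replace $h_e$ by
\[\min(u,kh_e).\]
This is an increasing bijection that preserves $s$, lies between $h_e$ and $u$, and differs from $h_e$ only at heights $O(\delta)$. The holonomy of $A$ remains at most $\id$. The holonomy on the other side of $e$ can only decrease. Each edge is altered at most once, so lifts of simple paths still change height by $O(\delta)\ll\ell$. At the end $s$ is parallel on all of $C_i$.

\emph{The discrete confoliation.} Over each column take the interval between the values of $s$ at its ends. Its Dedekind completion is a compact interval. Identify this with the column so that the values of $s$ correspond to the points of $D$. Transport along a wall, altered near its top and bottom as above, extends to a homeomorphism $h_e$ of its sides.

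By (D1) a loop meets the alterations of at most one disc. If this disc contains the top or bottom of the prism, the required inequality follows from Lemma \ref{cut}. Otherwise the prism is an outer prism for the disc, and the alterations have only lowered its holonomy.

\emph{Spheres.} Suppose there is a spherical leaf. By Lemma \ref{spheres}, $M=S^2\times S^1$ and all orbits are spherical leaves. Then no edge of $\partial D_i$ was altered, since that would have made a loop of an outer prism strict. So $s$ was parallel along $\partial D_i$ from the start. By Lemma \ref{cut} it was parallel on $C_i$, and nothing was altered at all. By Lemma \ref{plaque}, the points of $Y$ over $T$, away from its ends, lie on spherical leaves of the given confoliation. But every point of $\widehat M$ can be moved horizontally to a point over $T$ away from its ends. We may include in $Y$ such a point that is on no spherical leaf, which gives a contradiction.
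\end{proof}

\section{Removing minimal sets}\label{sminimal}
\subsection*{Blowing up orbits}
Let $G=\mathrm{Homeo}_+[0,1]$, and let $\tau^t$ be a flow in $G$ that moves all interior points upwards. Label the oriented edges of an orbit by elements of $G$. We require that edges in $D$ have trivial labels and that the product around each closed loop is at most $\id$.

Replace each point of the orbit by a copy of $[0,1]$, with summable lengths, and extend the maps $h_e$ by the labels. At points of $D$ we place the disc at the midpoint, and at the ends of $T$ we insert only the appropriate half. The result is a discrete confoliation, the {\bf blow-up}. Collapsing the inserted intervals maps its leaves onto old leaves.

On a non-compact leaf every real $2$-cochain is a coboundary $d\beta$. If $d\beta\le0$, the labels $\tau^{\beta(e)}$ satisfy the inequality. On compact surfaces we use the following.

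\begin{lem}\label{labels}
Let $P$ be a compact connected oriented cellulated surface of positive genus. Any labelling of $\partial P$ extends to $P$ so that the product around one face is less than $\id$ on $(0,1)$ and the products around the other faces are trivial.
\end{lem}
\begin{proof}
Remove the chosen face. We need a representation of the fundamental group in $G$ with prescribed conjugacy classes on the boundary components. As the genus is positive, it suffices that every $u\in G$ is a commutator. This holds because $u$ and $u^2$ have the same fixed points and move the other points in the same direction, so they are conjugate.
\end{proof}

Call a discrete confoliation {\bf good} if no leaf is a sphere and no leaf meets $D$.

\begin{lem}\label{good}
If there is a discrete confoliation without spherical leaves, then there is a good one. In a good one the union $\Lambda$ of all leaves is compact.
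\end{lem}
\begin{proof}
Blow up each of the finitely many leaves $L$ that meet $D$. If $L$ is closed, apply Lemma \ref{labels} to $L\setminus\Int D$ with trivial boundary labels. Otherwise choose $\beta$ with $d\beta=0$ on the faces $D_i$ and $d\beta=-1$ on the others, and add a coboundary so that $\beta$ vanishes on $\partial D$. In both cases every orbit through the interior of an inserted interval contains a strict loop. The only new leaves are two copies of $L$.

For compactness, suppose $x$ is joined to a strict loop by an edge path. We may assume that the path first follows a pattern to $\partial D$, if $x\in\Int D$, and avoids $\Int D$ after that. Transport along it is then defined on a neighbourhood of $x$ in $T$. Since strictness is an open condition, $T\setminus\Lambda$ is open.
\end{proof}

From now on our discrete confoliations are good. The closure of each leaf contains a minimal set.

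\subsection*{Attracting fences}
Let $\gamma$ be a simple cycle in a leaf, running along walls $e_1,\dots,e_n$. Let $J_0$ be a compact interval and $J_i=h_{e_i}(J_{i-1})$. We call this an {\bf attracting fence} if $J_0,\dots,J_{n-1}$ are disjoint from each other and from $D$, and $J_n\subset\Int J_0$.

\begin{lem}\label{fence}
Given an attracting fence, one can change the discrete confoliation so that all orbits meeting $\bigcup\Int J_i$ contain strict loops and all other orbits are unchanged.
\end{lem}
\begin{proof}
Choose a homeomorphism $k_0$ supported in $J_0$ with $k_0<\id$ on $\Int J_0$ and $k_0(\max J_n)<\min J_n$. Put $k_i=h_{e_i}k_{i-1}h_{e_i}^{-1}$, so that $k_i$ is supported in $J_i$. Then
\[k_n>k_0\quad\text{on }\Int J_0.\]
Indeed, off $J_n$ we have $k_n=\id$, and on $J_n$ we have $k_n\ge\min J_n>k_0$.

At the post containing $J_i$, for $0\le i<n$, the cycle $\gamma$ divides the other walls into those on its left and those on its right. For each wall $e$ on the right, oriented away from the post, replace $h_e$ by $h_ek_i^{-1}$. These changes are compatible because the $k_i$ have disjoint supports.

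In the holonomy of a prism the changes cancel, except where the prism lies along $\gamma$ on the right. There the effect is that of replacing $h_{e_i}$ by
\[k_i^{-1}h_{e_i}k_{i-1}=h_{e_i}\quad(i<n),\qquad k_0^{-1}h_{e_n}k_{n-1}=k_0^{-1}k_nh_{e_n}\quad(i=n).\]
The last map is at least $h_{e_n}$, and the prism on the right traverses $e_n$ backwards. So its holonomy decreases, strictly so on all loops through $\Int J_0$ at this corner. Every orbit that meets some $\Int J_i$ reaches $\Int J_0$ by following $\gamma$.
\end{proof}

\subsection*{Exceptional minimal sets}
\begin{lem}\label{nonplane}
Let $K$ be an exceptional minimal set with a leaf $L$ that is not a plane. Then there is a good discrete confoliation with fewer exceptional minimal sets.
\end{lem}
\begin{proof}
Since $L$ is non-compact, it contains a homologically non-trivial simple cycle $\gamma$, based at $x$ say. Let $h$ be its holonomy. Assume that $K$ accumulates on $x$ from above; the other case is symmetric. Choose $y_0>x$ so close to $x$ that, in either direction around $\gamma$, the images of $[x,y_0]$ at the vertices are disjoint and miss $D$.

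We first arrange that $h(y)\ne y$ for some $y\in(x,y_0)$. If there is no such point, choose one in $K\setminus L$, which is possible as $K$ is uncountable near $x$ on that side. The copy $\gamma'$ of $\gamma$ through this point is a simple cycle in a non-compact leaf. There is a cochain $\beta$ on this leaf with $d\beta\le0$ and $\beta(\gamma')\neq0$. Indeed, take a cocycle if $\gamma'$ is homologically non-trivial, and take $d\beta=-1$ if $\gamma'$ bounds a compact subsurface. Blow up with the labels $\tau^\beta$ and let $y$ be the inserted midpoint.

Orient $\gamma$ so that $h(y)<y$. Now blow up $L$ using a cocycle that is positive on $\gamma$, and let $x'$ be the midpoint of the interval inserted at $x$. Then $h(x')>x'$, so $J_0=[x',y]$ defines an attracting fence. By minimality, every orbit lying over $K$ meets $\Int J_0$. After applying Lemma \ref{fence}, all remaining leaves are old leaves outside $K$.
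\end{proof}

For minimal sets consisting of planes we use a measure. Let $\mu$ be a measure on $K$ invariant under the $h_e$. It gives a weight to each post, each wall (the measure of a side) and each prism (the measure of a vertical edge). Let $v,e,f$ be the three total weights and put $\chi(\mu)=v-e+f$.

\begin{lem}\label{measure}
A minimal set $K$ all of whose leaves are planes carries an invariant probability measure $\mu$ with full support, and $\chi(\mu)\le0$.
\end{lem}
\begin{proof}
Let $J$ be an interval in a post that has its endpoints in $K$ and whose interior meets $K$. A \emph{copy} of $J$ is its image under a composition of maps $h_e$ defined on all of it.

The lengths of the copies are bounded below. Otherwise short copies accumulate at a point of $K$, and by minimality some copy $h(J)$ lies in $\Int J$. The iterates of the lower end of $J$ then increase to a fixed point $x\in K$ of $h$. The germ of $h$ at $x$ is the holonomy of a closed path in a plane, so it is a product of conjugates of holonomies around faces. It therefore fixes all nearby points of $\Lambda$, a contradiction.

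Now let $J$ shrink to a point of $K$. Take a largest family of disjoint copies of $J$. Its cardinality is finite, and it tends to infinity because the leaves are infinite. For any interval $I$, the number of its members contained in $I$ differs by at most $2$ from the largest number of disjoint copies that fit in $I$. The latter number is the same for $I$ and $h_e(I)$. Hence any weak limit $\mu$ of the normalised counting measures on the lower endpoints is invariant. It has full support by minimality and no atoms since the leaves are infinite.

Let $X\subset K$ be non-empty, open and closed, with small measure. Each vertex outside $X$ selects, in a Borel way, an edge leading closer to $X$ in its leaf. These edges are distinct. They form finite trees, since the distance to $X$ is bounded, so their complement in a leaf is connected. Hence each face with no vertex in $X$ can select an unused edge leading closer to $X$ in this complement. These edges are also distinct. By invariance $e\ge v+f-C\mu(X)$, with $C$ independent of $X$. Let $\mu(X)\to0$.
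\end{proof}

\begin{lem}\label{planes}
The conclusion of Lemma \ref{nonplane} also holds if all leaves of $K$ are planes.
\end{lem}
\begin{proof}
We replace $K$ by a closed surface. Call a gap of $K$ in $T$ \emph{marked} if it meets $D$. Choose a finite disjoint union $\Delta^+$ of cellular discs in leaves of $K$, each containing a lower endpoint of a marked gap, so that all such endpoints are interior vertices. Every vertex of $\Delta^+$ is then the lower endpoint of a gap. Choose $\Delta^-$ in the same way for the upper endpoints. Remove from $T$ the marked gaps, the gaps above vertices of $\Delta^+$ and the gaps below vertices of $\Delta^-$. What remains is a finite union of intervals of positive measure, the \emph{blocks}.

Let $A\subset\R$ be the group generated by the measures of the blocks. In a side of a wall, the position of an endpoint of a block is the measure of the part of the side below it. Positions and $\chi(\mu)$ lie in $A$. Approximate a basis of $A$ by rationals and clear denominators. This gives a homomorphism $\lambda\colon A\to2\Z$ that preserves the signs of $\chi(\mu)$ and of all differences of positions.

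In each block $B$ choose $\lambda(\mu(B))$ points, including both endpoints. The two sides of a wall contain equally many chosen points, and we match them in order. Around each prism the matching is the identity. So the chosen points are the vertices of a closed oriented surface $S$, with
\[\chi(S)=\lambda(\chi(\mu))\le0.\]
Upper endpoints of blocks that were related by some $h_e$ are still matched, and so are lower endpoints. Thus $\Delta^+$ and $\Delta^-$ are subcomplexes of $S$.

\emph{All components of $S$ have positive genus.} Sending each vertex to the next chosen point above embeds $P=S\setminus\Int\Delta^+$ in $S$. Sending it to the next point below embeds $S\setminus\Int\Delta^-$ in $S$. Removing discs changes neither connectedness nor genus. So consecutive chosen points of a block lie on components of equal genus. By minimality, any two blocks are joined by a chain of blocks in which consecutive ones overlap in positive measure across a wall. Such blocks still contain matched points, by the choice of $\lambda$. Hence all components have the same genus, which is positive since $\chi(S)\le0$.

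\emph{The new maps.} The chosen points divide the sides of the walls into intervals. Keep $h_e$ on the intervals above edges of $\Delta^+$. Keep it also below the lowest chosen point of a side, and on any side without chosen points. The interval above a vertex of $P$ misses $D$. So what remains is to label the edges of $P$ by homeomorphisms of these intervals, the labels on $\partial P$ being given. Apply Lemma \ref{labels} to each component of $P$.

Every loop now lies in $S$, lies above a face of $P$, or is an old loop. So we have a discrete confoliation. An orbit that enters an open interval above a vertex of $P$ contains a strict loop. Any other orbit is a component of $S$ or an unchanged orbit outside $K$. Thus the result is good and has fewer exceptional minimal sets.
\end{proof}

\subsection*{Closed leaves}
\begin{lem}\label{closed}
If there is a good discrete confoliation without exceptional minimal sets, then there is one without leaves.
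\end{lem}
\begin{proof}
By Lemma \ref{finite} it suffices to remove one parallel class of closed leaves while creating no new leaves. Fix $x$ on a closed leaf $L$. Consider the points $y$ of closed leaves such that no image of the interval between $x$ and $y$ meets $D$. The holonomy of closed paths in $L$ acts on this set preserving order and with finite orbits, hence trivially. The set is closed, because $\Lambda$ is compact and misses $D$. Let $[a,b]$ be its convex hull. The images of $[a,b]$ along $L$ form a product $L\times[a,b]$ that contains the parallel class. If $a=b$, blow up $L$ with trivial labels so that $a<b$.

By maximality and Lemma \ref{reeb}, there is an oriented non-separating simple cycle $\gamma^+$ whose holonomy lowers points arbitrarily close to $b$ from above. Likewise there is one, $\gamma^-$, that raises points arbitrarily close to $a$ from below. Choose an integral cocycle $\beta$ on $L$ that is non-zero on both. Choose an increasing homeomorphism $u$ of $[a,b]$ with
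\[u^{\beta(\gamma^+)}>\id\ \text{ near }b,\qquad u^{\beta(\gamma^-)}<\id\ \text{ near }a.\]
We can do so with either no interior fixed point or exactly one, at which $u-\id$ changes sign. Replace the maps on $L\times[a,b]$ by $u^{\beta(e)}$.

Each of the two or three fixed points of $u$ now lies inside arbitrarily thin attracting fences, along $\gamma^+$, $\gamma^-$ or their reverses. Every orbit in $L\times[a,b]$ accumulates on one of these points. Choose the fences disjoint from each other and from the products belonging to other classes, and apply Lemma \ref{fence}.
\end{proof}

\section{Smoothing}\label{ssmooth}
\begin{prop}\label{smooth}
If there is a discrete confoliation without leaves, then there is a smooth transitive positive confoliation that is positively transverse to $V$ and tangent to $\varphi_t(D)$ for all small $|t|$.
\end{prop}
\begin{proof}
\emph{Smoothing the maps.} Blow up the orbits that meet $D$ with trivial labels. Near each point of $T\cap D$, parametrise the inserted interval by flow time. Each $h_e$ then commutes with the flow near the ends of its side. In particular it is smooth within some distance $t_0\ll\ell$ of the ends. Let $\mathcal C$ be the compact set of loops that start at distance at least $t_0/4$ from the top and bottom of their prisms. We claim that all of them can be made strict by composing the $h_e$ with arbitrarily small smooth diffeomorphisms supported in the interiors of the sides.

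Each loop in $\mathcal C$ is joined to a strict loop by a chain of loops in which consecutive ones share an edge not contained in $D$. Otherwise the loops that can be reached in this way, together with some of the $D_i$, would form a leaf. Here we use that at a vertex on $\partial D_i$ the outer loops form a fan joining the two edges in $\partial D_i$.

Suppose one prism along a wall $e$ is strict on a compact interval $I$ in the interior of a side. Compose $h_e$ with a small diffeomorphism, supported near $I$, that moves $I$ in the direction that lowers the holonomy of the other prism. Then both prisms are strict on $I$ and all inequalities persist. Working backwards along a chain makes all loops near its initial loop strict, in a neighbourhood that does not depend on the size of the perturbation. Finitely many such neighbourhoods cover $\mathcal C$. We treat them in turn, with perturbations so small that the remaining chains and the strictness already gained survive. This proves the claim.

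Now approximate each $h_e$ by a smooth diffeomorphism that agrees with it within $t_0/2$ of the ends. Loops in $\mathcal C$ stay strict and the other loops are unchanged. Every orbit still contains a strict loop, since from a point near $D$ one can follow a pattern to $\partial D$ and reach an outer loop in $\mathcal C$.

\emph{The plane field.} Foliate a neighbourhood of $D$ by the flow translates of slightly enlarged discs. Extend this to a smooth foliation transverse to $V$ near $T$. Near the boundary of a wall $e$ the foliation is given by a function $F$ with $\partial_zF>0$. We can normalise $F$ so that $F\circ h_e=F$ on the initial side, because $h_e$ commutes with the flow near the ends. Extend $F$ to a neighbourhood of the wall with $\partial_zF>0$. We obtain a smooth foliation near the boundaries of all prisms, with the prescribed holonomies.

It remains to fill in a slightly smaller copy $D^2\times[0,1]$ of each prism. Its boundary holonomy is a diffeomorphism $h\le\id$ that equals the identity near the ends. Use the linear isotopy from $\id$ to $h$ to choose polar coordinates, preserving the verticals, in which the foliation near the boundary is $\ker(dz+a(\theta,z)\,d\theta)$. Here $a\ge0$, and $a$ vanishes near $z=0,1$. Extend the plane field by
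\[\ker\bigl(dz+\psi(\rho)\,a(\theta,z)\,d\theta\bigr),\]
where $\psi$ rises monotonically from $0$ near the axis to $1$ near the boundary. This is a positive confoliation, and it is contact where $\psi'a>0$.

Every point is joined to $T$ by a Legendrian path along radii and walls, and from there to a strict loop. A strict loop passes through a point where $a>0$, and the radius from that point enters the contact region. So the confoliation is transitive.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sproof}
Necessity is Proposition \ref{nec}. For sufficiency, let $\xi$ be tangent to a confoliation as in the theorem and let $\epsilon>0$.

\subsection*{Step 1: Discretising}
Choose the discs of Section \ref{sdiscs} with $r$ small. Proposition \ref{discretise} and Lemma \ref{good} give a good discrete confoliation.

\subsection*{Step 2: Removing the leaves}
By Lemma \ref{finite} it has finitely many exceptional minimal sets. Lemmas \ref{nonplane} and \ref{planes} remove them one at a time. Lemma \ref{closed} then gives a discrete confoliation without leaves.

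\subsection*{Step 3: Smoothing and compressing}
Proposition \ref{smooth} gives a smooth transitive confoliation $\eta$ to which Lemma \ref{compress} applies. The confoliation $\Phi_*\eta$ is again transitive and lies within $C_0\epsilon$ of $\xi$. By (E2) there is a positive contact structure within $(C_0+1)\epsilon$ of $\xi$. As $C_0$ is absolute, this completes the proof. \qed

\medskip
\noindent Reversing the orientation of $M$ gives the statement for negative contact structures.

\section{Consequences and discussion}\label{scons}
\subsection*{Local criteria}
\begin{proof}[Proof of Theorem \ref{lip}(a)]
Legendrian lifts are unique, so (C1) and (C2) hold with $\widehat M=M$. In a flow box write $\alpha=dz-a\,dx-b\,dy$. Then $\alpha\wedge d\alpha=R\,dx\wedge dy\wedge dz$, where
\[R=a_y-b_x+ba_z-ab_z.\]
If $\xi$ is a limit of positive contact structures, then their lifts converge to those of $\xi$, so (C3) holds. At a point of differentiability, the holonomy around a square of side $t$ has displacement $-Rt^2+o(t^2)$. Hence $R\ge0$ almost everywhere.

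Conversely, suppose $R\ge0$ and mollify $a,b$ at scale $s$. As $a,b$ are Lipschitz, the new $R$ differs from the mollification of the old one by at most $Cs$. Now subtract $\sqrt s\,e^{Nx}$ from $b$, where $N$ exceeds the Lipschitz constant of $a$. This adds $\sqrt s\,e^{Nx}(N-a_z)$ to $R$, which makes it positive for small $s$. So $\xi$ is locally a limit of positive contact structures, and (C3) holds as before. Theorem \ref{main} applies.
\end{proof}

The next example rests on the non-uniqueness exploited by Bonatti and Franks \cite{BF}.

\begin{proof}[Proof of Theorem \ref{lip}(b)]
Let $x\in\R/4\Z$ and $y,w\in\R/2\pi\Z$. Choose a smooth function $d(x)\ge0$ with zero set $[-1,1]$. Choose a smooth $m(x)\ge0$ with integral $1$ and support in $(-1,1)$. For an integer $n\ge1$ put
\[Z(x,w)=c(x)\int_0^w\bigl(\sin^2t+d(x)^2\bigr)^n\,dt,\]
with $c$ chosen so that $Z(x,\pi)=\pi$. The substitution $z=Z(x,w)$ is a homeomorphism of $T^3$. It is a diffeomorphism off the two annuli $\{|x|\le1,\ w\in\{0,\pi\}\}$, on which $Z_x=Z_w=0$. In the coordinates $(x,y,z)$ define $\xi$ by
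\[dz=Z_x\,dx+Z_w\bigl(dy+\mathbf 1_{(0,\pi)}(w)\,m(x)\,dx\bigr).\]
This is continuous. Off the annuli it is the smooth foliation $dw=dy+\mathbf 1_{(0,\pi)}m\,dx$.

\emph{Regularity.} Near the annulus at $w=0$ let $\rho=(w^2+d^2)^{1/2}$. Then $Z_w$ is comparable to $\rho^{2n}$, $Z_x=O(\rho^{2n})$, and the second derivatives of $Z$ are $O(\rho^{2n-1})$. So the coefficients of $\xi$ have bounded $x$-derivatives at fixed $z$. Their $z$-derivatives are $O(\rho^{-1})=O(|z|^{-1/(2n+1)})$. The same holds at $w=\pi$, so $\xi$ is H\"older with exponent $2n/(2n+1)$.

\emph{Local approximation.} Away from the support of $m$, replacing $Z$ by $(Z+sw)/(1+s)$ gives smooth foliations that converge to $\xi$ as $s\to0$. For $|x|<1$ the function $Z$ depends only on $w$. Let $\sigma'=m$ with $0\le\sigma\le1$, and consider near $w=0$ the graphs
\[z=Z\bigl(\min(y+t,0)\bigr)+Z\bigl(\max(y+t+\sigma(x)-2,0)\bigr).\]
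They are of class $C^2$, are tangent to $\xi$, and increase weakly with $t$. Adding $st$ and smoothing gives product foliations on a fixed neighbourhood that converge to $\xi$. The case $w=\pi$ is the same. A product foliation $\ker dt$ is a limit of the contact structures $\ker(dt\pm s\,x\,dy)$.

\emph{The obstruction.} Go counterclockwise around the rectangle $[-2,2]\times[0,\pi]$, starting at $(-2,0)$. The lift starting at $w=-\pi/2$ ends at $-\pi/2-1$. The lift starting at $w=\pi/2$ ends at $\pi/2+1$. Both avoid the annuli, so every plane field close to $\xi$ also has one rising and one falling lift. Such a plane field is transverse to the $z$-circles, so if smooth it is a complete connection. By (E1) it is not a contact structure of either sign.
\end{proof}

\subsection*{Failure of uniqueness}
\begin{prop}\label{flex}
Let $\F$ be a smooth foliation and $\zeta_1,\dots,\zeta_k$ contact structures, all positively transverse to $V$. Then $\F$ is topologically isotopic to a $C^0$-foliation $\F'$, transverse to $V$, such that $T\F'$ lies in the $C^0$-closure of the isotopy class of every $\zeta_j$.
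\end{prop}
\begin{proof}
Suppose each $\zeta_j$ is within $d$ of $T\F$. Apply Section \ref{sdiscs} to $\xi=T\F$ with $\epsilon=d/\delta$. Then all our plane fields have slope $O(\delta)$ over the discs. So each of them can be put in radial coordinates, over a neighbourhood of $D_i$ and for $|z|\le\ell/4$, by a vertical isotopy supported within height $\ell$ of $D_i$.

This makes $\F$ tangent to $\varphi_t(D)$ for small $|t|$. It takes $\zeta_j$ to $\ker(dz+a\,d\theta)$, where $\partial_\rho a$ has the sign of $\zeta_j$ off the axis. Choose $\psi(\rho,z)\in[0,1]$ non-decreasing in $\rho$, independent of $\rho$ near the axis, zero near $D_i$, and one near the boundary of the coordinate region. Multiplying $a$ by $\psi+t(1-\psi)$ gives contact structures for $0<t\le1$. They are isotopic by Gray's theorem. Their limit at $t=0$ is tangent to the small flow translates of $D$.

Now apply Lemma \ref{compress} to these limits and to the foliation simultaneously. We obtain a smooth foliation $\F_1$ within $C_0d/\delta$ of $\F$, and contact structures isotopic to the $\zeta_j$ that are as close to $T\F_1$ as we wish. The vertical diffeomorphism taking $\F$ to $\F_1$ is arbitrarily $C^0$-small when $r$ is small.

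Iterate this with summable distances $d_n$. At each stage choose $r$ so small that the compositions $\Psi_n$ of the diffeomorphisms, their inverses and their vertical displacements all converge uniformly. The limit $\Psi$ is a homeomorphism isotopic to the identity. The plane fields $T\F_n$ converge to a continuous plane field $\xi'$ transverse to $V$. In flow boxes, the images under $\Psi_n$ of the plaques of $\F$ are graphs that converge together with their slopes. So $\F'=\Psi(\F)$ is a $C^0$-foliation tangent to $\xi'$. The contact structures of the $n$-th stage also converge to $\xi'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonunique}]
We use the conventions of Massot \cite{Mt}. Let $M$ be the Seifert manifold with invariants $(0,-1,(7,2),(7,2),(7,2))$. It is irreducible and contains no embedded incompressible torus. The subgroup $\Z/4\subset S^1$ acts freely, and the quotient has invariants $(0,-1,(7,1),(7,1),(7,1))$. This quotient is the unit cotangent bundle of the hyperbolic sphere with three cone points of order $7$. Let $\F$ be the pullback of the weak stable foliation of its geodesic flow. It is smooth and transverse to the fibers.

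The pullback of the canonical contact structure is tangent to the fibers. Adding a small multiple of a connection form gives an isotopic contact structure $\zeta_1$ that is positively transverse to them. Recall that the twisting number, an isotopy invariant, is the maximal twisting of a Legendrian curve isotopic to a regular fiber. Giroux \cite[\S3]{Gi} showed that the fiberwise $n$-fold cover of the canonical structure over a closed hyperbolic surface has twisting number $-n$. Lifting Legendrian curves to the circle bundle over a surface that covers the orbifold, we see that $\zeta_1$ has twisting number at most $-4$.

By \cite[Theorem B]{Mt}, a Seifert manifold $(g,b,(\alpha_i,\beta_i))$ has a transverse positive contact structure with twisting number at least $-1$ if there are integers $x_i$ with
\[\textstyle\sum x_i=2-2g,\qquad x_0-1<b,\qquad x_i-1<\beta_i/\alpha_i\quad(i>0).\]
The choice $(-1,1,1,1)$ gives such a structure $\zeta_2$ on $M$. It is not isotopic to $\zeta_1$. Apply Proposition \ref{flex} with $V$ tangent to the fibers. The resulting foliation is taut, since the fibers are closed transversals through every point.
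\end{proof}

The foliation in this example is topologically conjugate to an Anosov foliation, so its leaves satisfy all of Vogel's hypotheses. Thus the contact approximations of a $C^0$-foliation are not determined by its topological type. We do not know whether the same failure of uniqueness occurs on a hyperbolic manifold.

\end{document}
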